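# Parameterized Clique is W[1]-hard to approximate within $k^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$ it is W[1]-hard, under deterministic reductions, to distinguish graphs with a clique of size $k$ from graphs with no clique of size $k^{\varepsilon}$. The best ratio previously ruled out under $\mathrm{FPT}\ne\mathrm{W}[1]$ was $k^{o(1)}$. We move the constraints onto graphs with linear structure, in the sense of Dinur and Meir, and query only a sparse family of subspaces. The new ingredient is a use of Galois automorphisms that places arbitrarily many such graphs on one vector space of constant dimension.

## 1. Introduction

Given an $n$-vertex graph with a $k$-clique, how large a clique can be found in FPT time, that is, in time $f(k)\,n^{O(1)}$ for a computable $f$? Finding a $k$-clique is W[1]-hard [DF95]. In the unparameterized setting, approximation within $n^{1-\varepsilon}$ is NP-hard [Hås99, Zuc07]. We prove the parameterized counterpart of that theorem.

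### 1.1 Previous results

Under the standard assumption $\mathrm{FPT}\neq\mathrm W[1]$, the following was known.

* Lin [Lin21] ruled out every constant ratio.
* Karthik and Khot [KK22] ruled out ratio $k^{1/H(k)}$ for every computable, nondecreasing, unbounded $H$, using randomized reductions.
* Chen, Feng, Laekhanukit and Liu [CFLL23] gave a simpler deterministic proof. They reduce $k$-Clique to distinguishing clique number $K=q^k$ from clique number at most $q^{k-1}$, a gap of $K^{1/k}$.

All these ratios are $k^{o(1)}$. To our knowledge, no ratio $k^{\delta}$ with a fixed $\delta>0$ was known to be W[1]-hard.

Larger ratios required stronger assumptions. Lin, Ren, Sun and Wang [LRSW23] obtained a ratio $k^{1-o(1)}$ under the Exponential Time Hypothesis (ETH). Every ratio $o(k)$ was ruled out under Gap-ETH [CCK+17], and under a strong average-case planted clique hypothesis [MRS21]. Subexponential algorithms for 3-SAT announced by OpenAI and Anthropic in October 2026 refute ETH, and hence Gap-ETH (see [MIT26]). The two worst-case results therefore no longer give evidence of hardness. Our proofs do not depend on the status of ETH.

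### 1.2 New results

Write $\omega(G)$ for the clique number of a simple graph $G$.

**Theorem 1.** There is a deterministic algorithm that, given integers $k,d\ge2$ and an $n$-vertex graph $G$, outputs a graph $H$ and an integer $q\ge k$ such that:

* if $\omega(G)\ge k$, then $\omega(H)=q^d$;
* if $\omega(G)<k$, then $\omega(H)\le q$.

The integer $q$ depends only on $k$ and $d$. For some computable $f$, the graph $H$ has at most $f(k,d)\,n^{2d+1}$ vertices and the running time is $f(k,d)\,n^{O(d)}$.

**Corollary 2.** For every $\varepsilon\in(0,1)$, it is W[1]-hard, with parameter $K$, to distinguish $\omega(H)\ge K$ from $\omega(H)<K^{\varepsilon}$. Hence, unless $\mathrm{FPT}=\mathrm W[1]$, no FPT algorithm approximates $K$-Clique within $K^{1-\varepsilon}$.

The assumption is necessary, since Clique can be solved exactly in FPT time if $\mathrm{FPT}=\mathrm W[1]$.

Section 4 derives the same ratio for Independent Set, Set Packing, Induced Matching, and all hard cases of the Khot–Raman dichotomy for hereditary properties. We do not rule out every ratio $o(k)$. That stronger statement remains open under $\mathrm{FPT}\ne\mathrm W[1]$, and Section 5 shows where our reduction stops.

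### 1.3 The method and its sources

Dinur and Meir [DM10] amplify a gap when asking all tuples of questions is too expensive. They first move the instance onto a graph with *linear structure*: its vertices form a vector space, and its edges form a linear subspace that projects onto both endpoint spaces. Their example is the de Bruijn graph. It then suffices to ask for the restrictions of an assignment to low-dimensional subspaces, and a consistency test ties the answers to one global assignment.

Our construction resembles theirs, although we use none of their theorems. Our questions are the $q^d$ polynomials $P\in\mathbb F_q[X]$ of degree less than $d$. Question $P$ asks for the values of a subspace, of dimension at most $d$, of linear combinations of the unknowns. The $i$-th constraint of the instance is placed on the graph

$$\{(P,Q): P(\theta_i)=Q(\theta_i)\}$$

for a suitable $\theta_i\in\mathbb F_q$. This graph has linear structure. After a linear change of coordinates on each side, it is the graph of $(d-1)$-step walks in the de Bruijn graph on $\mathbb F_q^d$. Any $q+1$ questions contain two that are joined in it, which gives the gap of $q^d$ against $q$.

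The difficulty is that two answers joined in the $i$-th graph must reveal the unknowns of the $i$-th constraint, while $d$ stays independent of the number of constraints. Section 2 achieves this by twisting each constraint with its own field automorphism. Section 3 supplies a consistency test that loses nothing in the gap.

Several ingredients have earlier sources:

* Turning tests into a clique instance goes back to [FGLSS96].
* Labelling vertices by linear combinations and decoding from two labels is the approach of [Lin21, KK22, CFLL23, LRSW23].
* Our consistency test adapts the row-versus-column check for bivariate polynomials [BGW88, PS94].
* Linear combinations of automorphisms are familiar from rank-metric codes [Gab85], including codes built from several commuting automorphisms [ACLN21].

**Notation.** We write $[r]=\{1,\dots,r\}$, and $e_i$ for the $i$-th unit row vector. The space of polynomials over $\mathbb F$ of degree less than $d$ is $\mathbb F[X]_{<d}$.

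## 2. Decoding families in constant dimension

**Definition 3.** A family $(M_\alpha)_{\alpha\in I}$ of $d\times r$ matrices over a field is *$g$-decoding* if the following holds. For every $A\subseteq I$ with $|A|>g$ and every $i\in[r]$, there are distinct $\alpha,\beta\in A$ and a row vector $\lambda$ such that

$$\lambda\,(M_\alpha-M_\beta)=e_i .$$

For example, the $q^r$ matrices of size $1\times r$ over $\mathbb F_q$ form a $q^{r-1}$-decoding family. This is the Hadamard code used in the earlier W[1]-hardness proofs. Its exponent $\log g/\log|I|=1-1/r$ tends to $1$ as $r$ grows. We obtain exponent $1/d$ for every $r$.

**Theorem 4.** Given $r\ge1$ and $d\ge2$, one can compute a power of two $q>r$ and a $q$-decoding family of $q^d$ matrices of size $d\times r$ over $\mathbb F_q$.

**Proof.** *The field.* Let $p_1,\dots,p_r$ be the first $r$ primes that are at least $d$. Put

$$L=p_1\cdots p_r,\qquad q=2^L,\qquad \mathbb F=\mathbb F_q .$$

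Clearly $q>r$. For $i\in[r]$, define the automorphism

$$\sigma_i(a)=a^{2^{L/p_i}}$$

of $\mathbb F$. It has order $p_i$, and its fixed field has $2^{L/p_i}$ elements.

Let $F_i\subseteq\mathbb F$ be the subfield with $2^{p_i}$ elements. Choose $\theta_i\in F_i\setminus\mathbb F_2$, and let $O_i$ be the orbit of $\theta_i$ under $\sigma_i$. Since $\sigma_i$ is a power map, $O_i\subseteq F_i$. We use two properties.

**(a)** *If $j\ne i$, then $\sigma_j$ fixes every element of $O_i$.* Indeed, $p_i$ divides $L/p_j$, so $F_i$ lies in the fixed field of $\sigma_j$.

**(b)** *$|O_i|=p_i\ge d$.* Since $\gcd(p_i,L/p_i)=1$, the fixed field of $\sigma_i$ meets $F_i$ in $\mathbb F_2$. So $\sigma_i(\theta_i)\neq\theta_i$. The size of the orbit divides the prime $p_i$, and therefore equals it.

*The matrices.* The index set is $I=\mathbb F[X]_{<d}$, which has $q^d$ elements. For $P=\sum_{\ell=0}^{d-1}P_\ell X^\ell$, define

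$$M_P[\ell,j]=\sigma_j(P_\ell)\qquad(0\le \ell<d,\ j\in[r]).$$

Automorphisms are additive, so $M_P-M_Q=M_{P-Q}$. For $c\in\mathbb F$, let $v(c)=(1,c,\dots,c^{d-1})$. For every $R\in I$ and $j\in[r]$,

$$\bigl(v(c)\,M_R\bigr)_j=\sum_{\ell=0}^{d-1}c^\ell\,\sigma_j(R_\ell)=\sigma_j\Bigl(R\bigl(\sigma_j^{-1}(c)\bigr)\Bigr).\tag{1}$$

*Decoding.* Let $A\subseteq I$ with $|A|>q$, and let $i\in[r]$. By the pigeonhole principle, there are distinct $P,Q\in A$ with $P(\theta_i)=Q(\theta_i)$. Put $R=P-Q$.

The polynomial $R$ is nonzero and has degree less than $d$. It vanishes at $\theta_i$, but by (b) it does not vanish on all of $O_i$. The sequence

$$\theta_i,\ \sigma_i^{-1}(\theta_i),\ \sigma_i^{-2}(\theta_i),\ \dots$$

runs through $O_i$. Let $c$ be the term just before the first one at which $R$ is nonzero. Then

$$c\in O_i,\qquad R(c)=0,\qquad R\bigl(\sigma_i^{-1}(c)\bigr)\ne0 .$$

Now apply (1). For $j\neq i$, property (a) gives $\sigma_j^{-1}(c)=c$, so the $j$-th entry of $v(c)M_R$ is $\sigma_j(R(c))=0$. The $i$-th entry is

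$$\mu=\sigma_i\bigl(R(\sigma_i^{-1}(c))\bigr)\neq0 .$$

Thus $\lambda=\mu^{-1}v(c)$ satisfies $\lambda(M_P-M_Q)=e_i$. All the objects above can be found by finite search. ∎

## 3. The reduction

We now prove Theorem 1.

### 3.1 Setup

Let $r=\binom k2$, and list the pairs $(a,b)$ with $1\le a<b\le k$ as $(a_1,b_1),\dots,(a_r,b_r)$. Take $q$ and the family given by Theorem 4 for $r$ and $d$. Since $q>r\ge k-1$, we have $q\ge k$.

Put $K=q^d$, and let $\mathbb E$ be the extension of $\mathbb F_q$ with $K$ elements. The family remains $q$-decoding over $\mathbb E$. It has exactly $|\mathbb E|$ members, so we reindex it by an arbitrary bijection as $(M_\alpha)_{\alpha\in\mathbb E}$.

Let $h$ be the least positive integer with $K^{kh}\ge n$. Define the $\mathbb E$-vector spaces

$$W=\mathbb E^h,\qquad U=\bigl(\mathbb E[T]_{<k}\bigr)^h .$$

Then

$$n\le |U|=|W|^k\le K^k n.\tag{2}$$

An element $u\in U$ can be evaluated at $\beta\in\mathbb E$, giving $u(\beta)\in W$. Tuples of elements of $U$ are evaluated entry by entry. Polynomial interpolation gives the following fact.

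**(I)** For distinct $\beta_1,\dots,\beta_k\in\mathbb E$, the map $u\mapsto(u(\beta_1),\dots,u(\beta_k))$ is a bijection from $U$ to $W^k$.

Identify $V(G)$ with an arbitrary subset of $U$. Let $S\subseteq U^2$ be the set of ordered pairs of adjacent vertices. Since $G$ has no loops,

$$\omega(G)\ge k\iff\text{some }\mathbf u\in U^k\text{ has }(u_{a_i},u_{b_i})\in S\text{ for all }i\in[r].\tag{3}$$

Let $Z$ be either $U$ or $W$. For $\mathbf u=(u_1,\dots,u_k)\in Z^k$ and $\alpha\in\mathbb E$, define $\Lambda_\alpha(\mathbf u)\in(Z^2)^d$ by

$$\Lambda_\alpha(\mathbf u)_\ell=\sum_{j=1}^r M_\alpha[\ell,j]\cdot(u_{a_j},u_{b_j})\qquad(0\le\ell<d).$$

For $\lambda\in\mathbb E^d$ and $y\in(Z^2)^d$, write $\lambda y=\sum_\ell\lambda_\ell\, y_\ell\in Z^2$.

Evaluation at a point is $\mathbb E$-linear. So for all $\mathbf u\in U^k$ and $\alpha,\beta\in\mathbb E$,

$$\bigl(\Lambda_\alpha(\mathbf u)\bigr)(\beta)=\Lambda_\alpha\bigl(\mathbf u(\beta)\bigr).\tag{4}$$

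The definition of $\Lambda$ also gives

$$\lambda(M_\alpha-M_\beta)=e_i\ \Longrightarrow\ \lambda\bigl(\Lambda_\alpha(\mathbf u)-\Lambda_\beta(\mathbf u)\bigr)=(u_{a_i},u_{b_i}).\tag{5}$$

### 3.2 The graph $H$

The **vertices** of $H$ are the triples

$$(\alpha,y,z)\in\mathbb E\times(U^2)^d\times W^k\quad\text{with}\quad y(\alpha)=\Lambda_\alpha(z).$$

For a clique $\mathbf u$ of $G$, the intended values are $y=\Lambda_\alpha(\mathbf u)$ and $z=\mathbf u(\alpha)$. Thus $y$ holds a few linear combinations of whole vertex names, and $z$ holds a $1/k$ fraction of the information in every name.

Two vertices $(\alpha,y,z)$ and $(\beta,y',z')$ are **adjacent** if all three of the following conditions hold.

* **(E1)** $\alpha\ne\beta$.
* **(E2)** $y(\beta)=\Lambda_\alpha(z')$ and $y'(\alpha)=\Lambda_\beta(z)$.
* **(E3)** For every $i\in[r]$ and $\lambda\in\mathbb E^d$ with $\lambda(M_\alpha-M_\beta)=e_i$, we have $\lambda(y-y')\in S$.

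The relation is symmetric. For (E3), this follows by replacing $\lambda$ with $-\lambda$.

By (2), the number of vertices is at most

$$K\,|U|^{2d}\,|W|^k=K\,|U|^{2d+1}\le K^{1+k(2d+1)}\,n^{2d+1}.$$

The fields and matrices depend only on $k$ and $d$. Adjacency can be tested by trying all $rK^d$ pairs $(i,\lambda)$. So $H$ can be built deterministically in time $f(k,d)\,n^{O(d)}$ for a computable $f$.

### 3.3 Completeness

Suppose $\omega(G)\ge k$, and take $\mathbf u$ as in (3). Consider the $K$ triples

$$\bigl(\alpha,\ \Lambda_\alpha(\mathbf u),\ \mathbf u(\alpha)\bigr),\qquad\alpha\in\mathbb E .$$

By (4), they are vertices of $H$ and every two of them satisfy (E2). By (5) and the choice of $\mathbf u$, every two satisfy (E3). Condition (E1) is clear, so they form a clique.

By (E1), no clique has more than $K$ vertices. Hence $\omega(H)=K=q^d$.

### 3.4 Soundness

**Lemma 5.** Let $C$ be a clique of $H$ with at least $k$ vertices. There is a single $\mathbf u\in U^k$ such that $y=\Lambda_\alpha(\mathbf u)$ for every $(\alpha,y,z)\in C$.

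**Proof.** Choose $k$ distinct vertices $(\beta_s,y^{(s)},z^{(s)})$ of $C$, for $s\in[k]$. The $\beta_s$ are distinct by (E1). Applying (I) to each of the $k$ entries, we find $\mathbf u\in U^k$ with

$$\mathbf u(\beta_s)=z^{(s)}\qquad\text{for all }s\in[k].$$

Let $(\alpha,y,z)$ be any vertex of $C$, and let $s\in[k]$. Then $y(\beta_s)=\Lambda_\alpha(z^{(s)})$. If $(\alpha,y,z)$ is the $s$-th chosen vertex, this is the condition for being a vertex. Otherwise it is (E2). Together with (4), this gives

$$y(\beta_s)=\Lambda_\alpha\bigl(\mathbf u(\beta_s)\bigr)=\bigl(\Lambda_\alpha(\mathbf u)\bigr)(\beta_s).$$

So $y$ and $\Lambda_\alpha(\mathbf u)$ are tuples of elements of $U$ that agree at $k$ distinct points. By (I), they are equal. ∎

Now suppose $H$ has a clique $C$ with $|C|>q$. Since $q\ge k$, Lemma 5 provides $\mathbf u\in U^k$. Let $A\subseteq\mathbb E$ be the set of first coordinates of the vertices of $C$. By (E1), $|A|=|C|>q$.

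Fix $i\in[r]$. The family is $q$-decoding, so there are distinct $\alpha,\beta\in A$ and $\lambda\in\mathbb E^d$ with $\lambda(M_\alpha-M_\beta)=e_i$. Let $(\alpha,y,z)$ and $(\beta,y',z')$ be the corresponding vertices of $C$. By (5), Lemma 5 and (E3), in that order,

$$(u_{a_i},u_{b_i})=\lambda\bigl(\Lambda_\alpha(\mathbf u)-\Lambda_\beta(\mathbf u)\bigr)=\lambda(y-y')\in S .$$

This holds for every $i$ with the same $\mathbf u$, so $\omega(G)\ge k$ by (3). Equivalently, $\omega(G)<k$ implies $\omega(H)\le q$. This proves Theorem 1. ∎

## 4. Consequences

**Proof of Corollary 2.** Fix an integer $d>1/\varepsilon$. For this constant $d$, Theorem 1 is an FPT reduction from $k$-Clique, which is W[1]-complete [DF95]. The new parameter is $K=q^d$. In the negative case, $\omega(H)\le K^{1/d}<K^\varepsilon$.

An FPT algorithm with ratio $K^{1-\varepsilon}$ would distinguish the two cases. We run it for its promised time bound and check whether it has output a clique of size at least $K^\varepsilon$. ∎

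Since $\omega(H)\le K$ in both cases, the corollary also applies to algorithms that are not given $K$ and run in time $f(\omega(H))\,|V(H)|^{O(1)}$.

A graph class is *hereditary* if it is closed under taking induced subgraphs. Khot and Raman [KR02] classified the problem of finding a $k$-vertex induced subgraph in such a class. Its W[1]-hard cases are those in item 4 below.

**Corollary 6.** For every $\varepsilon\in(0,1)$ and each of the following maximization problems, it is W[1]-hard, with parameter $K$, to distinguish optimum at least $K$ from optimum less than $K^\varepsilon$.

1. Independent Set.
2. Set Packing.
3. Induced Matching.
4. Largest induced subgraph in $\Pi$, for any fixed hereditary class $\Pi$ that contains all edgeless graphs but not all complete graphs, or all complete graphs but not all edgeless graphs.

**Proof.** Let $J$ be the complement of the graph $H$ from Theorem 1. Its independence number is $\omega(H)$, which proves item 1.

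For item 2, assign to each vertex $v$ of $J$ the set consisting of $v$ and its incident edges. Packings of these sets correspond exactly to independent sets of $J$.

For item 3, attach a new pendant vertex to each vertex of $J$. The pendant edges at an independent set form an induced matching. Conversely, every edge has an endpoint in $J$, and choosing one such endpoint from each edge of an induced matching gives an independent set of $J$. So the optimum is $\omega(H)$.

For item 4, suppose that $\Pi$ contains all edgeless graphs and omits the complete graph on $s$ vertices. If $\omega(H)=K$, then $J$ has a $K$-vertex induced subgraph in $\Pi$. If $\omega(H)\le q$, an induced subgraph of $J$ in $\Pi$ has no clique of size $s$ and no independent set of size $q+1$. By the Erdős–Szekeres bound on Ramsey numbers, its number of vertices is less than

$$\binom{q+s-1}{s-1}\le(q+1)^{s-1}\le q^{2s}=K^{2s/d}.$$

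Take $d>2s/\varepsilon$. The other case is the same, with $H$ in place of $J$. ∎

A standard diagonalization gives a single ratio of the form $K^{1-o(1)}$, the form obtained under ETH in [LRSW23].

**Corollary 7.** If $\mathrm{FPT}\neq\mathrm W[1]$, there is a function $\eta(K)\to0$, not necessarily computable, such that no FPT algorithm distinguishes $\omega(H)\ge K$ from $\omega(H)\le K^{\eta(K)}$ for $K\ge2$.

**Proof.** List as $(\mathcal A_j,f_j,c_j)_{j\ge2}$ all triples consisting of an algorithm, a total computable function and a positive integer. Put $K_1=1$.

Given $K_{j-1}$, there is an instance $(H,K_j)$ with the following properties:

* $K_j>K_{j-1}$;
* $\omega(H)\ge K_j$ or $\omega(H)\le K_j^{1/j}$;
* $\mathcal A_j$ does not answer it correctly within $f_j(K_j)\,|V(H)|^{c_j}$ steps.

Otherwise, Theorem 1 with $d=j$ would solve $k$-Clique in FPT time for all $k>K_{j-1}$, and brute force would handle the finitely many smaller values of $k$.

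Set $\eta(K)=1/j$ for $K_{j-1}<K\le K_j$. Then $\eta(K)\to 0$, and every triple fails on some instance of the resulting gap problem. ∎

## 5. The limit of the method

The reduction runs in FPT time only when $d$ is constant. We show that for constant $d$, no decoding family has $g=K^{o(1)}$. Theorem 4 is therefore optimal up to the dependence of the exponent on $d$. The results above do not rely on this section.

We use a theorem of Sudakov and Tomon [ST22]. Consider a graph on $N$ points of $\mathbb F^a$, for any field $\mathbb F$. Suppose adjacency of $x$ and $x'$ is a Boolean function of which of $b$ given polynomials, each of degree at most $D$, vanish at $(x,x')$. Then the graph has a clique or an independent set of size at least $cN^\gamma$, where $c,\gamma>0$ depend only on $a$, $b$ and $D$.

**Proposition 8.** For every $d$ there are $c_d,\gamma_d>0$ such that every $g$-decoding family of $K$ matrices of size $d\times r$ with $r>d$ satisfies $g\ge c_dK^{\gamma_d}$.

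**Proof.** Delete all but the first $d+1$ columns. The family remains $g$-decoding. No matrix occurs more than $g$ times, so there are at least $K/g$ distinct matrices.

For $i\in[d+1]$, let $\Gamma_i$ be the graph on these matrices that joins $M$ and $M'$ when $e_i$ lies in the row space of $M-M'$. This condition says that appending the row $e_i$ does not change the rank. It is therefore determined by the vanishing of minors, whose number and degree are bounded in terms of $d$.

Apply the cited theorem $d+1$ times in succession. This gives a nonempty set $A$ of size at least $c(K/g)^\gamma$ that is a clique or an independent set in each $\Gamma_i$, where $c,\gamma>0$ depend only on $d$.

A row space of dimension at most $d$ cannot contain all of $e_1,\dots,e_{d+1}$. So $A$ is independent in some $\Gamma_i$, and hence $|A|\le g$. It follows that $g^{1+\gamma}\ge cK^\gamma$. ∎

Ruling out every ratio $o(k)$ under $\mathrm{FPT}\neq\mathrm W[1]$ therefore needs more than a better decoding family.
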